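# Polynomials with optimal expansion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We exhibit a polynomial $f\in\mathbb Z[x,y]$ such that $|f(A,B)|\gg n^2$ for all sets $A,B$ of $n$ complex numbers. The best exponent previously known for any bivariate polynomial was $3/2$, over the reals. More generally, for every $k$ we construct a polynomial in $k$ variables that takes $\gg n^k$ values on every product of $k$ sets of size $n$. We also show that almost every polynomial of sufficiently unbalanced bidegree satisfies $|f(A,A)|\gg|A|^2$. The proofs use heights of algebraic numbers in place of incidence geometry.

## 1. Introduction

### Previous results

A bivariate polynomial is *special* if it has the form $\chi(\varphi(x)+\psi(y))$ or $\chi(\varphi(x)\psi(y))$ for univariate polynomials $\chi,\varphi,\psi$. Let $f$ be real and not special, and let $A,B,C\subset\mathbb R$ have size $n$.

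Elekes and Rónyai [ER] proved that $|f(A,B)|$ is superlinear in $n$. Raz, Sharir and Solymosi [RSS] proved that $|f(A,B)|\gg n^{4/3}$, and that the surface $z=f(x,y)$ contains $O(n^{11/6})$ points of $A\times B\times C$. Raz, Sharir and de Zeeuw [RSZ] extended these bounds to $\mathbb C$. Over $\mathbb R$, Solymosi and Zahl [SZ] improved the two exponents to $3/2$ and $12/7$.

The goal of this line of work was Elekes's conjecture that $|f(A,B)|\gg_{f,\varepsilon}n^{2-\varepsilon}$; see the survey [dZ]. After the sum-product conjecture over $\mathbb R$ was disproved [BSSZ], Pohoata [P2] showed that Elekes's conjecture fails for $x+y+(x-y)^2$. Related counterexamples appear in [RSW].

This leaves the question of whether the conjectured bound holds for *any* polynomial. To my knowledge, no exponent above $3/2$ was known for any bivariate polynomial on arbitrary real sets, even when $A=B$. Stronger results required restrictions on the sets, such as a small product set [P1]. There are also conditional results for sets of rationals [MRSW].

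With more variables, Garaev and Konyagin [GK] found a polynomial in $k+2$ variables that takes $\gg|A|^k$ values on every finite $A\subset\mathbb C$. They asked whether fewer variables suffice, noting that at least $k$ are needed.

### New results

**Theorem 1.** *Let $m\ge10^7$ be an integer and let*
$$f(x,y)=(x^m-y)\,\big((2x)^m-y\big)\,(y^m-x).$$
*For all $A,B\subset\mathbb C$ with $|A|=|B|=n$,*
$$|f(A,B)|\gg_m n^2 .$$
*Moreover, for every finite $C\subset\mathbb C$, the number of $(a,b)\in A\times B$ with $f(a,b)\in C$ is $O_m(n^{3/2}+n|C|^{1/2})$.*

Thus Elekes's conjecture holds for this polynomial, over $\mathbb C$ and with $\varepsilon=0$. Its graph contains $O(n^{3/2})$ points of any $n\times n\times n$ grid.

For $x=(x_1,\dots,x_k)$, let $x^{(i)}$ denote $x$ with its $i$th coordinate deleted. For $y=(y_1,\dots,y_{k-1})$ and a positive integer $l$, put $L_l(y)=\sum_{\nu=1}^{k-1}l^\nu y_\nu$.

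**Theorem 2.** *Let $k\ge3$, let $m$ be sufficiently large in terms of $k$, and let*
$$F(x_1,\dots,x_k)=\prod_{i=1}^k\ \prod_{\sigma=1}^2\ \prod_{l=1}^{4k^2}\Big((\sigma x_i)^m-L_l(x^{(i)})\Big).$$
*Then $|F(A_1,\dots,A_k)|\gg_{k,m}n^k$ for all $A_1,\dots,A_k\subset\mathbb C$ of size $n$.*

Theorems 1 and 2 answer the question of Garaev and Konyagin with the least possible number of variables.

These polynomials are designed for the purpose. When the two sets coincide, optimal expansion is also typical in a wide range of bidegrees.

**Theorem 3.** *Let $e\ge3$ and $D>4e$. Consider polynomials $f=\sum_{j=0}^e g_j(x)y^j$ with all $\deg g_j\le D$. There is $c=c(D,e)>0$ such that each of the following polynomials takes at least $c|A|^2$ values on $A\times A$, for every finite $A\subset\mathbb C$:*

*(a) $f+ty$ for all but finitely many integers $t$, whenever $f\in\mathbb Q[x,y]$ and $g_{e-1}/g_e$ is a rational function of degree greater than $4e$;*

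*(b) every $f$ whose $(D+1)(e+1)$ coefficients are algebraically independent over $\mathbb Q$, and hence Lebesgue-almost every real $f$.*

Theorem 1 also has a consequence for distinct distances.

**Corollary 4.** *There are two algebraic arcs in $\mathbb R^8$ such that any $n$ points on the first and any $n$ points on the second have $\gg n^2$ distinct distances between them.*

*Proof.* The polynomial of Theorem 1 has six monomials, so $f(x,y)=u(x)\cdot w(y)$ for polynomial maps $u,w:\mathbb R\to\mathbb R^6$. Take $R$ large and consider, for $x,y\in[0,1]$, the points
$$\big(u(x),\sqrt{R-|u(x)|^2},0\big),\qquad \big(w(y),0,\sqrt{R-|w(y)|^2}\big).$$
Their squared distance is $2R-2f(x,y)$. ∎

We do not improve the exponent $3/2$ for *all* non-special polynomials. By [P2], the best exponent valid for all of them is less than $2$, and its value remains open.

### The method

Suppose for illustration that the inputs are integers and $f(x,y)=f(x',y')\neq0$. The largest factor on the left must have a large common divisor with some factor on the right. Each factor is a huge number depending on one variable, minus the other variable.

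Fix the two variables that produce the huge numbers. A determinant argument then confines the other two variables to a curve of degree at most $34$. The equation $f(x,y)=f(x',y')$ places them on a second curve, which is usually irreducible of much larger degree. So each of the $O(n^2)$ choices usually yields only $O(1)$ collisions.

Written in terms of heights, this argument is uniform over all number fields. The additional difficulty is that zeros of one factor can cancel poles of another. We show that this happens for few inputs.

The reduction to counting collisions on curves follows [RSS]. The generalized gcd is standard [Si]. Lemma 5 is a Johnson-type bound in the spirit of Lenstra [Le], and Lemmas 6 and 10 use the determinant method of Bombieri and Pila [BP]. I understand that the product formula also plays a role in recent work on pinned distances [OA]; no result of that work is used here.

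## 2. Preliminaries

### Two reductions

Let $F\in\mathbb Q[x_1,\dots,x_k]$, and let $A_1,\dots,A_k\subset\mathbb C$ have size $n$. A *collision* is an ordered pair of points of $A_1\times\dots\times A_k$ at which $F$ takes the same value.

Suppose that there are only $O(n^k)$ collisions among the points outside some set $\mathcal E$. By Cauchy–Schwarz, for every finite $C$,
$$\#\{p\in A_1\times\dots\times A_k:F(p)\in C\}\le|\mathcal E|+O(n^{k/2}|C|^{1/2}).\tag{1}$$
If $|\mathcal E|=o(n^k)$, taking $C$ to be the image gives $|F(A_1,\dots,A_k)|\gg n^k$.

We may assume that the sets $A_i$ lie in a number field. Indeed, consider the $\mathbb Q$-algebra generated by their elements, together with the inverses of all nonzero differences within each $A_i$ and within $F(A_1,\dots,A_k)$. By the Nullstellensatz it has a homomorphism to $\overline{\mathbb Q}$. This map is injective on each $A_i$, and it neither creates nor destroys collisions.

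### Heights

Let $K$ be a number field containing all the numbers under discussion. No constant below depends on $K$. At each place $v$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value of $\mathbb Q$. For a finitely supported function $\varphi$ on the places, write
$$\int\varphi=\sum_v\frac{[K_v:\mathbb Q_v]}{[K:\mathbb Q]}\,\varphi(v).$$
Let $\iota$ be the indicator function of the archimedean places, so that $\int\iota=1$. The product formula says that $\int\log|\alpha|=0$ for $\alpha\ne0$.

The *pole function* of $\alpha$ and, for $\alpha\ne0$, its *zero function* are
$$\pi(\alpha):v\mapsto\max(0,\log|\alpha|_v),\qquad \zeta(\alpha)=\pi(1/\alpha).$$
The Weil height is $h(\alpha)=\int\pi(\alpha)$. It equals $\int\zeta(\alpha)$ when $\alpha\neq0$, and it satisfies $h(\alpha^m)=mh(\alpha)$. Whenever the terms are defined,
$$\pi(\alpha\beta)\le\pi(\alpha)+\pi(\beta),\qquad \pi(\alpha\pm\beta)\le\pi(\alpha)+\pi(\beta)+\iota,\tag{2}$$
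$$\min(\zeta(\alpha),\zeta(\beta))\le\zeta(\alpha-\beta)+\iota.\tag{3}$$

For nonnegative functions put $\langle\varphi,\psi\rangle=\int\min(\varphi,\psi)$. This pairing is monotone and subadditive in each argument. Define
$$\gamma(\alpha,\beta)=\langle\zeta(\alpha),\zeta(\beta)\rangle.$$
For nonzero rational integers, $\gamma$ is the logarithm of the gcd.

Let $H\ge1$, and let $a\ne a'$ have height at most $H$. For every $U\ne a,a'$, (2) and (3) give
$$\gamma(U-a,U-a')\le h(a-a')+1\le4H.\tag{4}$$
For nonnegative functions $\varphi_i$, we also have
$$\sum_i\int\varphi_i\le\int\max_i\varphi_i+\sum_{i<j}\langle\varphi_i,\varphi_j\rangle,\tag{5}$$
because the corresponding inequality holds at each place.

### Two gcd lemmas

**Lemma 5.** *Let $w\geq0$ be a finitely supported function on the places, and let $H\ge1$. If $a_1,\dots,a_N$ are distinct, differ from $U$, and have height at most $H$, then*
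$$\sum_{i=1}^N\langle\zeta(U-a_i),w\rangle\le\int w+2N^2H.$$

*Proof.* Apply (5) to $\varphi_i=\min(\zeta(U-a_i),w)$ and use (4). ∎

**Lemma 6.** *Let $d\ge6$ be an integer, let $H\ge1$, and suppose that $h(U),h(V)\le T$. Let $S$ be the set of $(a,b)\in K^2$ with $a\ne U$, $b\ne V$, $h(a),h(b)\le H$ and*
$$\gamma(U-a,V-b)>\frac{2T}{d}+3d^2H.$$
*Then some nonzero polynomial of degree less than $d$ in each variable vanishes on $S$.*

*Proof.* Put $N=d^2$ and $\mathbf r(X,Y)=(X^sY^t)_{0\le s,t<d}$. If there is no such polynomial, the vectors $\mathbf r(a,b)$ with $(a,b)\in S$ span $K^N$. We can then extend the nonzero vector $\mathbf r(U,V)$ to a basis using vectors $\mathbf r(a_i,b_i)$, where $(a_i,b_i)\in S$ for $1\le i\le N-1$. Let $\Delta\ne0$ be the determinant with these $N$ rows, and put
$$\delta_i=\min(\zeta(U-a_i),\zeta(V-b_i)).$$

Fix a place. Write $\mu=\max(1,|U|)\max(1,|V|)$ and $\mu_i=\max(1,|a_i|)\max(1,|b_i|)$. The entries of $\mathbf r(a_j,b_j)$ have absolute value at most $\mu_j^{d-1}$.

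Choose $i$ with $\delta_i$ maximal at this place. If $\delta_i>0$, subtract $\mathbf r(a_i,b_i)$ from the row $\mathbf r(U,V)$. Each new entry $U^sV^t-a_i^sb_i^t$ telescopes into fewer than $2d$ terms, each a monomial times $U-a_i$ or $V-b_i$. Its absolute value is therefore at most
$$(2d)^{\iota}\exp(-\delta_i)\,(\mu\mu_i)^{d-1}.$$
If $\delta_i=0$, the entries of $\mathbf r(U,V)$ already satisfy this bound. In either case,
$$\log|\Delta|\le\iota\log(2d\cdot N!)-\max_i\delta_i+(d-1)\log\mu+2(d-1)\sum_j\log\mu_j.$$
The product formula now gives
$$\int\max_i\delta_i\le\log(2d\cdot N!)+2(d-1)T+4(d-1)(N-1)H.$$

Any two of the chosen points differ in some coordinate, so $\langle\delta_i,\delta_j\rangle\le4H$ for $i\ne j$, by (4). Also $\log(2d\cdot N!)\le2d(N-1)$. Applying (5) and dividing by $N-1=d^2-1$, we obtain
$$\frac1{N-1}\sum_i\gamma(U-a_i,V-b_i)\le\frac{2T}{d+1}+(2d^2+6d)H\le\frac{2T}d+3d^2H.$$
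This contradicts the definition of $S$. ∎

## 3. Proof of Theorem 1

Implied constants in this section depend only on $m$. Put $u_1(s)=u_3(s)=s^m$ and $u_2(s)=(2s)^m$. For $p=(x,y)\in A\times B$, set
$$(s_1,t_1)=(s_2,t_2)=(x,y),\qquad(s_3,t_3)=(y,x),$$
and write $U_i=u_i(s_i)$ and $G_i=U_i-t_i$. Then $f(p)=G_1G_2G_3$. Define
$$T=T(p)=\max_ih(U_i),\qquad H=H(p)=3T/m.$$
Both coordinates of $p$ have height at most $H$. If $x\ne0$, then $\log2\le h(x)+h(2x)$, so $T>m/3$ and $H>1$. This is the purpose of the factor containing $2x$.

Let $i(p)$ be the least $i$ with $h(U_i)=T$. Call $p$ *good* if $x\neq0$, $f(p)\ne0$, and
$$\gamma(G_{i(p)},f(p))\ge T/2.$$
By (1), Theorem 1 follows from the next two propositions.

**Proposition 7.** *All but $O(n^{3/2})$ points of $A\times B$ are good.*

*Proof.* At most $4n$ points have $x=0$ or $f(p)=0$. Consider any other point that is not good, and put $i=i(p)$. By (2),
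$$\zeta(G_i)\le\zeta(f(p))+\sum_{j\ne i}\big(\pi(U_j)+\pi(t_j)+\iota\big).$$
Pairing both sides with $\zeta(G_i)$ gives
$$T-2H\le h(G_i)\le T/2+\sum_{j\ne i}\langle\zeta(G_i),\pi(U_j)\rangle+4H.$$
Since $6H\le T/10$, some $j\ne i$ satisfies
$$\langle\zeta(G_i),\pi(U_j)\rangle\ge T/5.\tag{6}$$
We count these points separately for each pair $(i,j)$.

*Case 1: $\{i,j\}=\{1,2\}$.* Fixing $x$ determines $U_i$, $U_j$, $T$ and $H$. If six values of $y$ occurred, Lemma 5 with $w=\pi(U_j)$ would give $6T/5\le T+72H$, which is false. So this case contributes $O(n)$ points.

*Case 2: $3\in\{i,j\}$.* Write $(s,t)=(s_i,t_i)$, so that $U_j=u_j(t)$. Regard the points being counted as the edges $(s,t)$ of a bipartite graph. Put
$$T_s=h(u_i(s)),\qquad w_t=\pi(u_j(t)),\qquad W_t=\int w_t.$$
On every edge we have $T(p)=T_s$, and (6) gives
$$T_s/5\le\langle\zeta(u_i(s)-t),w_t\rangle\le W_t\le T_s.\tag{7}$$
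Say that $t$ *links* two of its neighbours $s\ne s'$ if
$$\gamma(u_i(s)-t,\,u_i(s')-t)\ge\max(T_s,T_{s'})/225.$$

Take any ten neighbours $s$ of $t$. The functions $\varphi_s=\min(\zeta(u_i(s)-t),w_t)$ are bounded by $w_t$, and each has integral at least $W_t/5$. By (5), one of the $45$ pairs satisfies $\langle\varphi_s,\varphi_{s'}\rangle\ge W_t/45$. By (7), $t$ links this pair. Averaging over all sets of ten neighbours shows that a vertex $t$ of degree $D_t\ge10$ links at least $\frac1{45}\binom{D_t}2$ pairs.

Conversely, fix a linked pair $s,s'$ for which $U=u_i(s)$ and $U'=u_i(s')$ are distinct. Put $T_*=\max(T_s,T_{s'})$ and $w=\zeta(U-U')+\iota$. Then $\int w\le2T_*+2\le3T_*$. Every $t$ linking the pair has height at most $3T_*/m$, and by (3) it satisfies
$$\langle\zeta(U-t),w\rangle\ge T_*/225.$$
If there were $900$ such $t$, Lemma 5 would give
$$4T_*\le3T_*+6\cdot900^2\,T_*/m,$$
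which is false for $m\ge10^7$.

There are at most $mn$ pairs with $u_i(s)=u_i(s')$, and each is linked by at most $n$ vertices. Altogether $\sum_tD_t^2=O(n^2)$. By Cauchy–Schwarz, the graph has $O(n^{3/2})$ edges. ∎

**Proposition 8.** *There are $O(n^2)$ collisions between good points.*

*Proof.* By symmetry, it suffices to count collisions $(p,p')$ with $T(p')\le T(p)=T$. Put $i=i(p)$, and use primes for quantities attached to $p'$. We have
$$\zeta(f(p))=\zeta(f(p'))\le\zeta(G_1')+\zeta(G_2')+\zeta(G_3').$$
Since $p$ is good, some $j$ satisfies
$$\gamma(G_i,G_j')\ge T/6.\tag{8}$$

Fix $i$, $j$, and the coordinates $s=s_i$ and $s'=s_j'$. There are $O(n^2)$ choices. They determine $U=u_i(s)$, $V=u_j(s')$, $T=h(U)$ and $H=3T/m$, with $h(V)\le T$. The remaining coordinates $t=t_i$ and $t'=t_j'$ have height at most $H$. By (8),
$$\gamma(U-t,V-t')\ge\frac T6>\frac{2T}{18}+3\cdot18^2H.$$
Lemma 6 with $d=18$ places all the possible pairs $(t,t')$ on a single curve of degree at most $34$.

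Define $f_1(s,t)=f_2(s,t)=f(s,t)$ and $f_3(s,t)=f(t,s)$. The pairs $(t,t')$ are also zeros of
$$P_{s,s'}(t,t')=f_i(s,t)-f_j(s',t').$$
As a polynomial in $t$, each $f_i(s,t)$ has degree $m+2$ or $2m+1$ and a constant leading coefficient. Hence the total degree of $P_{s,s'}$ is independent of $(s,s')$ and exceeds $34$.

We claim that $P_{s,s'}$ is irreducible over $\mathbb C$ unless $(s,s')$ lies on a fixed algebraic curve. Reducibility is a Zariski closed condition on plane curves of a given degree, so it suffices to check the single pair $(s,s')=(0,1)$. The polynomials
$$f(0,t)=t^{m+2},\qquad f(t,0)=-2^mt^{2m+1}$$
are monomials. The polynomials $f(1,t')$ and $f(t',1)$ have simple roots at $2^m$ and $1/2$, respectively. So $P_{0,1}$ is irreducible by Eisenstein's criterion over $\mathbb C[t']$. This proves the claim.

When $P_{s,s'}$ is irreducible, Bézout's theorem leaves at most $34(2m+1)$ pairs $(t,t')$. By the claim, there are only $O(n)$ other choices of $(s,s')$, and each leaves at most $(2m+1)n$ pairs. The total is $O(n^2)$. ∎

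## 4. Proof of Theorem 2

Put $r=4k^2$, $R=2kr$ and $\eta=1/(4rR)$. Denote the $R$ factors of $F$ by $G_\lambda$, where $\lambda=(i,\sigma,l)$. For a grid point $x\ne0$, put
$$T=T(x)=\max_{i,\sigma}h((\sigma x_i)^m).$$
As before, $T>m/3$. So there is a constant $C_k\geq3$ such that every $L_l(x^{(i)})$ has height at most $H=C_kT/m$, and $H\ge1$. By taking $m$ large, we make $H/T$ as small as we wish in terms of $k$.

### Step 1: discarding $O(n^{k-1})$ points

Discard the points with $F(x)=0$, and those with $L_l(x^{(i)})=L_{l'}(x^{(i)})$ for some $i$ and some $l\ne l'$. They lie on a fixed hypersurface, so there are $O(n^{k-1})$ of them.

For each remaining $x$, choose $(i,\sigma)$ attaining the maximum $T$, and write
$$U=(\sigma x_i)^m,\qquad\varphi_l=\zeta\big(U-L_l(x^{(i)})\big)\quad(1\le l\le r).$$
Call $x$ *good* if
$$\big\langle\varphi_l,\pi((\sigma'x_a)^m)\big\rangle\le\eta T\quad\text{for all }l,a,\sigma'.\tag{9}$$

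To count the failures of (9), fix $i,\sigma,l,a,\sigma'$. Since $k\ge3$, there is an index $b\notin\{i,a\}$. Fix every coordinate except $x_b$. This determines $U$, $T$, $H$ and $w=\pi((\sigma'x_a)^m)$, with $\int w\le T$. Different values of $x_b$ give different values of $L_l(x^{(i)})$. If $N=2/\eta$ of them violated (9), Lemma 5 would give $2T\le T+2N^2H$, which is false for large $m$.

Thus all but $O(n^{k-1})$ points are good. By (1), it remains to show that good points have $O(n^k)$ collisions.

### Step 2: a collision produces $k$ large gcds

Consider a collision $(x,x')$ of good points with $T(x')\le T(x)=T$. By (2), for every $l$,
$$\varphi_l\le\sum_\lambda\zeta(G_\lambda(x'))+\sum_\lambda\pi(G_\lambda(x)).\tag{10}$$
Form a bipartite graph by joining $l$ to $\lambda$ when $\langle\varphi_l,\zeta(G_\lambda(x'))\rangle>\eta T$. Take a maximal matching, of size $q$. Let $\psi$ be the maximum of the $\varphi_l$ over unmatched $l$, with $\psi=0$ if there are none. Since $\int\varphi_l\geq T-2H$, (4) and (5) give
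$$\int\psi\ge(r-q)T-O_k(H).$$

The function $\psi$ is bounded by the right side of (10). We pair it with each term there.

- If $\lambda$ is matched, then $\langle\psi,\zeta(G_\lambda(x'))\rangle\le h(G_\lambda(x'))\le T+2H$.
- If $\lambda$ is unmatched, then $\langle\psi,\zeta(G_\lambda(x'))\rangle\le r\eta T$, by maximality.
- For every $\lambda$, we have $\langle\psi,\pi(G_\lambda(x))\rangle\le r\eta T+2H$, by (2) and (9).

Consequently
$$\int\psi\le qT+2Rr\eta T+O_k(H)=(q+\tfrac12)T+O_k(H).$$
For large $m$ this gives $r-2q<1$, so $q\ge2k^2$.

A matched index $\lambda=(j,\sigma',l')$ has only $2k$ possibilities for $(j,\sigma')$. Hence $k$ edges of the matching share the same $(j,\sigma')$. Put $V=(\sigma'x'_j)^m$, $y=x^{(i)}$ and $y'=x'^{(j)}$. We have found distinct $l_1,\dots,l_k$ and distinct $l_1',\dots,l_k'$ such that
$$\gamma\big(U-L_{l_\nu}(y),\,V-L_{l'_\nu}(y')\big)>\eta T\qquad(1\le\nu\le k).$$

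Fix all these indices, and fix $s=x_i$ and $s'=x'_j$. There are $O(n^2)$ choices, and each determines $U,V,T,H$. Apply Lemma 6 with $d=4/\eta$, taking $m$ large enough that $3d^2H\le\eta T/2$. We obtain a nonzero polynomial $Q$ of degree $O_k(1)$ such that every collision with these data satisfies
$$Q\big(L_{l_\nu}(y),L_{l'_\nu}(y')\big)=0\quad(1\le\nu\le k),\qquad F_i(s,y)=F_j(s',y').\tag{11}$$
Here $F_i(s,y)$ denotes $F$ evaluated with $i$th coordinate $s$ and remaining coordinates $y$.

### Step 3: the dimension of the solution set

**Lemma 9.** *The variety in $\mathbb C^{2k-2}$ defined by (11) has dimension at most $k-1$. Its dimension is at most $k-2$ unless $F_i(s,0)=F_j(s',0)$.*

*Proof.* Let $W$ be an irreducible component of dimension at least $k-1$. If $y$ were constant on $W$, the last equation in (11) would confine $y'$ to a hypersurface in $\mathbb C^{k-1}$, giving $\dim W\le k-2$. So $y$ is not constant on $W$, and likewise neither is $y'$.

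Consider the functions $a_\nu=L_{l_\nu}(y)$ and $b_\nu=L_{l'_\nu}(y')$ on $W$. Any $k-1$ of the forms $L_l$ are linearly independent, by the Vandermonde determinant. So there are relations
$$\sum_{\nu=1}^k\alpha_\nu a_\nu=0,\qquad\sum_{\nu=1}^k\beta_\nu b_\nu=0$$
in which all the constants $\alpha_\nu,\beta_\nu$ are nonzero.

Let $\Omega$ be the space of rational $1$-forms on $W$. It has dimension $\dim W$ over $\mathbb C(W)$. Since $a_\nu$ and $b_\nu$ are algebraically dependent, we can write
$$\mathrm da_\nu=p_\nu\omega_\nu,\qquad \mathrm db_\nu=q_\nu\omega_\nu$$
with $\omega_\nu\in\Omega$ and $p_\nu,q_\nu\in\mathbb C(W)$. If both differentials vanish, we take $\omega_\nu$, $p_\nu$ and $q_\nu$ all zero.

The $k$ forms $\omega_\nu$ span $\Omega$, so their space of linear relations has dimension $k-\dim W\le1$. Both $(\alpha_\nu p_\nu)_\nu$ and $(\beta_\nu q_\nu)_\nu$ are nonzero relations. Hence $\dim W=k-1$, and for some nonzero $\theta\in\mathbb C(W)$,
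$$\beta_\nu q_\nu=\theta\alpha_\nu p_\nu\quad\text{for all }\nu.$$

No $\omega_\nu$ is zero, since otherwise the $\nu$th unit vector would be a second independent relation. It follows that every $p_\nu$ is nonzero, so $\mathrm da_1,\dots,\mathrm da_{k-1}$ is a basis of $\Omega$. Differentiating $\beta_\nu\,\mathrm db_\nu=\theta\alpha_\nu\,\mathrm da_\nu$ gives
$$\mathrm d\theta\wedge \mathrm da_1=\mathrm d\theta\wedge \mathrm da_2=0.$$
As $k\ge3$, the forms $\mathrm da_1,\mathrm da_2$ are independent. So $\theta$ is a nonzero constant.

Each $\beta_\nu b_\nu-\theta\alpha_\nu a_\nu$ is therefore constant on $W$. Thus $y'=My+\tau$ on $W$, for an invertible constant matrix $M$ and a constant vector $\tau$. The coordinates of $y$ are algebraically independent on $W$, so we have a polynomial identity
$$F_i(s,y)=F_j(s',My+\tau).\tag{12}$$

Each nonlinear factor in the product defining $F_i(s,y)$ has the form $(\sigma y_\nu)^m-\ell(y)$, where $\ell$ is a nonconstant affine function not involving $y_\nu$. Such a factor is irreducible and has no terms of degree $m-1$. The same description applies to $F_j(s',y')$.

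By unique factorization in (12), the nonlinear factors of $F_j(s',y')$ still have no terms of degree $m-1$ after the substitution $y'=My+\tau$. Hence $m\tau_\nu(My)_\nu^{m-1}=0$ for every $\nu$, so $\tau=0$. Setting $y=0$ in (12) gives $F_i(s,0)=F_j(s',0)$. ∎

A variety of dimension $\delta$, defined by equations of bounded degree in a fixed affine space, contains $O(n^\delta)$ points of a product of $n$-element sets. This is the Schwartz–Zippel bound for varieties; see the appendix of [RSZ].

Each $F_i(s,0)$ is a nonzero constant times a positive power of $s$. So only $O(n)$ pairs $(s,s')$ satisfy $F_i(s,0)=F_j(s',0)$. By Lemma 9, the number of collisions between good points is
$$O(n^2\cdot n^{k-2})+O(n\cdot n^{k-1})=O(n^k).$$
This proves Theorem 2. ∎

## 5. Proof of Theorem 3

The height of a projective point is $h(z_0:\dots:z_N)=\int\max_i\log|z_i|$. It is at least $h(z_i/z_j)$ whenever $z_j\neq0$. The height $h(P)$ of a nonzero polynomial is that of its coefficient vector.

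We use the standard fact that a morphism $\Phi$ between projective spaces over $\overline{\mathbb Q}$, given by forms of degree $M$ without a common zero, satisfies
$$h(\Phi(z))=Mh(z)+O_\Phi(1).\tag{13}$$
See [HS, Theorem B.2.5].

**Lemma 10.** *For every $e$ there are constants $N_e$ and $C_e$ with the following property. Let $P\in\overline{\mathbb Q}[y,y']$ be irreducible of total degree $e$. If $P$ has more than $N_e$ zeros whose coordinates have height at most $H$, then*
$$h(P)\le(4e+\tfrac12)H+C_e.$$

*Proof.* Let $\mathcal P_d$ be the space of bivariate polynomials of degree at most $d$. Put $M=\dim\mathcal P_{d-e}$ and $N=\dim\mathcal P_d-M$. Then $M=d^2/2+O_e(d)$ and $N=de+O_e(1)$. Choose $d$ so large that $2dN/M\le4e+\frac12$, and put $N_e=de$.

By Bézout's theorem, the members of $\mathcal P_d$ vanishing at the given zeros form exactly the subspace $P\cdot\mathcal P_{d-e}$. This subspace is thus the common kernel of $N$ independent evaluations at those zeros. Up to signs and a common scalar, its Plücker coordinates are the maximal minors of the evaluation matrix. Expanding the minors shows that its Plücker point has height at most $2dNH+\log N!$.

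On the other hand, the Plücker coordinates of $P\cdot\mathcal P_{d-e}$ are forms of degree $M$ in the coefficients of $P$. They have no common zero, because multiplication by any nonzero polynomial is injective. By (13), the same height equals $Mh(P)+O_e(1)$. Comparing the two estimates proves the lemma. ∎

### Proof of (a)

Write $f_t=f+ty$ and $P_{a,a'}(y,y')=f_t(a,y)-f_t(a',y')$.

*These curves have large height.* Let $a,a'\in\overline{\mathbb Q}$ with $g_e(a)\ne0$. Since $e\ge3$, the coefficients of $P_{a,a'}$ include $g_e(a)$, $g_{e-1}(a)$ and $g_1(a)+t$. By (13) and (2), for $t\neq0$,
$$h(P_{a,a'})\ge h\left(\frac{g_{e-1}(a)}{g_e(a)}\right)\ge(4e+1)h(a)-O_f(1),$$
$$h(P_{a,a'})\ge h\left(\frac{g_1(a)+t}{g_e(a)}\right)\ge\log|t|-O_f(h(a)+1).$$
Use the first bound when $h(a)$ exceeds a suitable constant, and the second otherwise. For all sufficiently large $|t|$, uniformly in $a$ and $a'$, we get
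$$h(P_{a,a'})>(4e+\tfrac12)h(a)+C_e.\tag{14}$$

*These curves are usually irreducible.* Put $\Delta(x,z)=\operatorname{Res}_y(f_t-z,\partial_yf_t)$. When $g_e(a)\ne0$, the polynomial $\Delta(a,\cdot)$ has degree $e-1$, and its roots are the critical values of $f_t(a,\cdot)$. Define
$$\rho(x,x')=g_e(x)g_e(x')\operatorname{Res}_z\big(\Delta(x,z),\Delta(x',z)\big).$$
This polynomial has degree $O_{D,e}(1)$.

If $\rho(a,a')\ne0$, then $f_t(a,\cdot)$ and $f_t(a',\cdot)$ have no common critical value, so the affine curve $P_{a,a'}=0$ is smooth. Its leading form $g_e(a)y^e-g_e(a')y'^e$ has distinct linear factors, so its projective closure is also smooth. Hence $P_{a,a'}$ is irreducible.

Suppose that $\rho$ vanishes identically. Then $\Delta(x,z)$ and $\Delta(x',z)$ have a common factor, which can depend only on $z$. So $\Delta(x,z_0)\equiv0$ for some $z_0$. It follows that $f_t-z_0$ has a repeated irreducible factor. This factor divides both $\partial_xf$ and $\partial_yf+t$. The nonzero polynomial $\partial_xf$ has finitely many irreducible factors, and each allows at most one value of $t$. Thus $\rho\not\equiv0$ for all but finitely many $t$.

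*Counting collisions.* Fix $t$ for which (14) holds and $\rho\not\equiv0$. By Section 2, we may assume that $A\subset\overline{\mathbb Q}$. We may also assume that $|A|$ is large in terms of $D$. Remove the zeros of $g_e$ from $A$ and sort the remaining elements by height. This gives subsets $A',B'$ of a common size $n\gg|A|$ such that $h(b)\le h(a)$ for all $a\in A'$ and $b\in B'$.

Let $a,a'\in A'$. If $\rho(a,a')\ne0$, then (14) and Lemma 10 with $H=h(a)$ show that $P_{a,a'}$ has at most $N_e$ zeros in $B'\times B'$. There are $O_{D,e}(n)$ other pairs $(a,a')$, and each gives at most $en$ zeros. So $f_t$ has $O_{D,e}(n^2)$ collisions on $A'\times B'$. Now (1) proves (a), with $c$ depending only on $D$ and $e$.

### Proof of (b)

Let $\xi$ be the coefficient vector of $f$, and fix a finite $A\subset\mathbb C$. Let $S$ be the ring generated over $\mathbb Q[\xi]$ by $A$ and the inverses of the nonzero differences of elements of $A$.

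The ring $S$ is a domain, finitely generated over $\mathbb Q[\xi]$. So there is a nonzero $u\in\mathbb Q[\xi]$ such that every homomorphism $\mathbb Q[\xi]\to\overline{\mathbb Q}$ not killing $u$ extends to $S$ [AM, Proposition 5.23].

Choose a rational polynomial $\tilde f$ in our coefficient space such that $u(\tilde f)\ne0$ and $\tilde g_{e-1},\tilde g_e$ are coprime of degree $D$. For a sufficiently large integer $t$, part (a) applies to $\tilde f+ty$, and $u(\tilde f+ty)\ne0$.

Specialize $f$ to $\tilde f+ty$ and extend this specialization to $S$. The extension is injective on $A$. It maps $f(A,A)$ onto a set that has at least $c|A|^2$ elements, by (a). Therefore $|f(A,A)|\ge c|A|^2$. ∎
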